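\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{defin}{Definition}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Abn}{{\rm Abn}}

\begin{document}

\title{Abnormal Trajectories Fill Free Nilpotent Lie Groups of Large Step}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Sard conjecture asserts that the abnormal trajectories of a bracket generating distribution issuing from one point cover a set of measure zero. It was recently disproved for smooth distributions by Lerario, Rizzi and Tiberio, who asked whether it holds for real-analytic distributions and for Carnot groups. We show that it fails in both classes, already in rank 2. In the free nilpotent Lie group with $r\geq 2$ generators and of any sufficiently large step, {\it every} point is joined to the identity by an abnormal trajectory of class $C^\infty$. So the endpoint map of this group has no regular values. We also give an explicit polynomial rank 2 distribution on $\R^4$, the lowest possible dimension, whose abnormal trajectories from one point fill a neighborhood of that point. The proofs are based on averaging of branching abnormal extremals and on a complete description of their conservation laws by means of periods of polynomial 1-forms on parabolas.
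\end{abstract}

\section{Introduction}

Let $D$ be an $(r,n)$-distribution, that is, a rank $r$ subbundle of the tangent bundle of an $n$-dimensional manifold $M$. Its powers are $D^1=D$ and $D^{j+1}=D^j+[D,D^j]$, and $D$ is {\it bracket generating} if they exhaust each tangent space. Curves of class $W^{1,2}$ tangent to $D$ are called {\it horizontal}. The {\it endpoint map} of a point $p_0\in M$ sends a horizontal curve $\gamma:[0,1]\to M$ with $\gamma(0)=p_0$ to $\gamma(1)$. Its critical points are the {\it abnormal trajectories}, and its critical values form the {\it abnormal set} $\Abn_D(p_0)$. We ask how large this set can be when $D$ is given by polynomials.

For $r=2$ the nonconstant abnormal trajectories are projections of {\it abnormal extremals}, which are curves in the annihilator $(D^2)^\perp\subset T^*M$. Outside $(D^3)^\perp$ these curves are the leaves of a foliation. Zelenko \cite{zel} obtained differential invariants of $D$ from the dynamics of this foliation, and his approach later gave canonical frames at generic points of all non-Goursat rank 2 distributions \cite{dz,day}. The projections of the leaves starting over $p_0$ depend on $n-4$ parameters, so they sweep out a set of dimension at most $n-3$. This count says nothing about extremals that enter $(D^3)^\perp$, where they can branch. The {\it Sard conjecture}, attributed to Zhitomirskii and Montgomery \cite[section 10.2]{mont}, states that $\Abn_D(p_0)$ nevertheless has measure zero for every bracket generating $D$. Agrachev \cite[Problem III]{open} asked the weaker question whether an endpoint map must have at least one regular value.

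The conjecture is true in dimension 3, where for analytic distributions a much stronger form holds \cite{bfpr}. It is also true for $(3,4)$-distributions \cite{bpr}. Among Carnot groups it was proved in step 2 \cite{lmopv}, in rank 2 and step 4, in rank 3 and step 3 \cite{bv}, and for all metabelian groups of rank 2 \cite{metab}. In every Carnot group it holds for trajectories with piecewise entire controls \cite{lrt1}. In the opposite direction, Lerario, Rizzi and Tiberio \cite{lrt2} constructed a smooth $(2,4)$-distribution whose endpoint map has no regular values. Wang and Zelenko \cite{wz} then constructed an equiregular $(2,9)$-distribution with the same property. Both examples use a coefficient assembled from infinitely many bump functions. The cases of real-analytic distributions and of Carnot groups were left open in \cite{lrt2}.

We answer both questions in the negative, already for rank 2. Let $G_{r,s}$ be the simply connected Lie group of the free nilpotent Lie algebra with $r$ generators and of step $s$, with the left-invariant distribution spanned by the generators. Our main result (Theorem \ref{main}) is that

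\medskip
{\it for $r\geq2$ and $s\geq 2000\,r^{12}$ the abnormal set of $G_{r,s}$ is the whole group.}
\medskip

\noindent We also prove (Theorem \ref{four}) that {\it the abnormal set of an explicit polynomial $(2,4)$-distribution contains a neighborhood of the base point.}

Let us describe the method. We consider extremals lying on a reducible hypersurface $fk=0$. At the intersection of its components an extremal may pass from one component to another. The idea of making infinitely many choices between the branches of a factorized curvature comes from \cite{lrt2}, where it realizes Kupka's counterexample \cite{kupka} to the Morse--Sard theorem. There the branches are fixed plane curves meeting in infinitely many accumulating points, which analytic curves cannot do. In our construction the branch $k=0$ depends on additional phase variables, and each passage along it changes these variables slightly. The average effect of many passages is a bracket generating control system, which we can steer at will. Together with a dilation symmetry this allows us to bring an open set of states to the origin in finite length. The switchings accumulate as in the Fuller phenomenon \cite{zb}.

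Section 2 develops this mechanism, and section 3 applies it in dimension 4. For the free groups one must in addition control all iterated integrals of order at most $s$. In section 4 we take a family of parabolas as the moving branch and determine all conservation laws of weight at most $s$ of the branching extremals. In section 5 we show that these laws are the only constraints on the endpoints of closed extremals. Their number is bounded independently of $s$, and they depend linearly on parameters whose number grows with $s$. So for a given target point the parameters can be found by linear algebra. A count of unknowns against equations in large step was used by Hakavuori \cite{hak} for another purpose, namely to make the trajectories of a given polynomial vector field abnormal.

\section{Averaging of branching abnormal extremals}

{\bf 2.1 Preliminaries.} We use three standard facts about a family of smooth vector fields (see \cite[chapter 5]{as}). Its orbits are immersed submanifolds tangent to all brackets of the fields (the orbit theorem). A bracket generating family on a connected manifold has a single orbit (the Rashevskii--Chow theorem). For analytic fields the brackets span exactly the tangent space to the orbit (Nagano's theorem).

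Let $q=(x,y)\in\R^2$, let $f(q)$ be a nonzero homogeneous polynomial of degree $m$, and let ${\cal L}$ be a finite union of lines through the origin on which $f$ vanishes. Put
$$E=x\partial_x+y\partial_y,\qquad \varpi=x\,dy-y\,dx,\qquad \om=f\varpi .$$
Let $W=\R^{2l}$ have coordinates $\zeta=(\xi_1,\ldots,\xi_l,\eta_1,\ldots,\eta_l)$. Assign the weight $1$ to $x$ and $y$, and positive integer weights $w_i$ and $s-w_i$ to $\xi_i$ and $\eta_i$. The differential of a coordinate has the same weight as the coordinate. Denote the corresponding dilations by $\delta_\lambda$, $\lambda>0$.

For a function $F(q,\zeta)$ let $d_qF$ be its differential with respect to $q$, and let
$$\vec F=\sum_i\bigl(F_{\eta_i}\partial_{\xi_i}-F_{\xi_i}\partial_{\eta_i}\bigr).$$
Take a homogeneous polynomial $h(q,\zeta)$ of weight $s-m-2$ and set
\begin{equation}\label{kdef}
k=Eh+(m+2)h,\qquad\mbox{so that}\qquad d_q(h\om)=fk\,dx\wedge dy .
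\end{equation}
Given $\e>0$, by a {\it trajectory} we mean a curve $(q(t),\zeta(t))$ satisfying
\begin{equation}\label{sys}
d\xi_i=\e h_{\eta_i}\,\om,\qquad d\eta_i=-\e h_{\xi_i}\,\om .
\end{equation}
Note that $\zeta$ stays constant while $q$ moves along a line through the origin. Along trajectories the differential of $F$ equals
$$d_\e F=d_qF+\e\,\vec h(F)\,\om .$$

Consider the form $\Lambda=h\om-\e^{-1}\sum\eta_i\,d\xi_i$. By (\ref{kdef}),
$$d\Lambda=fk\,dx\wedge dy-\e^{-1}\sum_i(d\eta_i+\e h_{\xi_i}\om)\wedge(d\xi_i-\e h_{\eta_i}\om).$$
Therefore, if $\gamma_\tau$ is a family of trajectories on $[0,1]$ with a common initial point and $v(t)$ is its variation field at $\tau=0$, then
\begin{equation}\label{var}
\frac{d}{d\tau}\Bigr|_{\tau=0}\int_{\gamma_\tau}\Lambda=\Lambda\bigl(v(1)\bigr)+\int_0^1 fk\;(dx\wedge dy)(v,\dot\gamma_0)\,dt .
\end{equation}
The last integral vanishes for the following curves.

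\begin{defin}
A trajectory is called admissible if it is of class $C^\infty$, all its derivatives vanish at both ends, and at each of its points either $q\in{\cal L}$ or $k=0$.
\end{defin}

Admissible curves can be concatenated, reversed and dilated. A finite concatenation of smooth arcs of trajectories satisfying the last condition becomes admissible after a reparametrization, which we make without further mention.
\medskip

{\bf 2.2 Moves and the averaged system.} Fix a polynomial $h^0$ as above, and let $C_\zeta=\{q:k(q,\zeta)=0\}$ be the corresponding plane curves. Let $U\subset W$ be a connected open set invariant under dilations. Suppose that we are given oriented compact arcs $a_1(\zeta),\ldots,a_N(\zeta)$ of $C_\zeta$, depending smoothly on $\zeta\in U$. We assume that $d_qk\neq0$ along them and that their ends are points of transversal intersection of $C_\zeta$ with ${\cal L}\setminus\{0\}$.

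Near such an arc, equations (\ref{sys}) together with $d_\e k=0$ define a line field on the hypersurface $k=0$. It depends smoothly on $(h,\e)$ near $(h^0,0)$, and at $(h^0,0)$ the arc itself is an integral curve. So for $\zeta$ in a compact subset of $U$ and $(h,\e)$ close to $(h^0,0)$ the following admissible curve is defined. Start at $(0,\zeta)$ and go along ${\cal L}$ to the point of $k=0$ near the beginning of $a_j(\zeta)$. Follow the line field until it meets ${\cal L}$ near the end of $a_j(\zeta)$. Then return to $q=0$ along ${\cal L}$. We call this curve, and also its reverse, a {\it move}.

Its terminal point depends smoothly on $(\zeta,h,\e)$ and equals $(0,\zeta)$ for $\e=0$. By (\ref{sys}) the move takes $\zeta$ to
\begin{equation}\label{move}
\zeta+\e\bigl(Z_j(\zeta)+o(1)\bigr),\qquad\mbox{where}\quad Z_j(\zeta)=\int_{a_j(\zeta)}\vec{h^0}\,\om .
\end{equation}
Here $o(1)\to0$ as $(h,\e)\to(h^0,0)$, uniformly on compact subsets of $U$. For the reverse move $Z_j$ is replaced by $-Z_j$.

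By a {\it planar form} we mean a form $\theta=\theta_1dx+\theta_2dy$ whose coefficients are polynomials in $(q,\zeta)$. Let $J_j^\theta(\zeta)$ be its integral, with $\zeta$ frozen, over the closed contour made of $a_j(\zeta)$ and two radial segments. The integral of $\theta$ over the move is $J_j^\theta(\zeta)+o(1)$.

An {\it averaged path} $\sigma$ is a finite concatenation of integral curves of the fields $\pm Z_j$ in $U$. Denote by $J^\theta(\sigma)$ the sum of the time integrals of the corresponding functions $\pm J^\theta_j$ over its pieces.

\begin{lemma}\label{euler}
Let $\sigma$ be an averaged path from $\zeta$ to $\zeta'$. Suppose that
$$(\zeta_\nu,h_\nu,\e_\nu,\theta_\nu)\to(\zeta,h^0,0,\theta),$$
where $\e_\nu>0$ and the $\theta_\nu$ are planar forms of bounded degree. Starting from $(0,\zeta_\nu)$, replace each piece of $\sigma$ of duration $t$ by $\lfloor t/\e_\nu\rfloor$ corresponding moves. For large $\nu$ this gives an admissible curve $\sigma_\nu$. Its terminal point tends to $(0,\zeta')$, and $\e_\nu\int_{\sigma_\nu}\theta_\nu\to J^\theta(\sigma)$.
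\end{lemma}

{\bf Proof.} Add a coordinate $u$ recording the integral of $\e_\nu\theta_\nu$. By the above, a move is a step of size $\e_\nu$ of the Euler method for the smooth field $\pm(Z_j+J_j^\theta\partial_u)$, with error $o(\e_\nu)$ uniformly on a compact neighborhood of $\sigma$. The discrete Gronwall inequality gives the claim. $\Box$
\medskip

{\bf 2.3 Reaching the origin.}

\begin{prop}\label{zeno}
Suppose that $Z_1,\ldots,Z_N$ are bracket generating on $U$, and let $V\subset U$ be a closed ball. There is a constant $A$ with the following property. For all $(h,\e)$ sufficiently close to $(h^0,0)$ with $\e>0$, and all $\zeta\in V$, there is an admissible curve from $(0,\zeta)$ to $(0,0)$ which stays in the ball of radius $A$ and whose projection to the $q$-plane has length at most $A/\e$.
\end{prop}

{\bf Proof.} Let $\zeta^*$ be the center of $V$. By the Rashevskii--Chow theorem each $\zeta\in V$ is joined to $\delta_{1/2}\zeta^*$ by an averaged path. By Lemma \ref{euler} the corresponding chain of moves ends in $\delta_{1/2}V$ for all initial points and parameters in some neighborhood of $(\zeta,h^0,0)$. Cover $V\times\{(h^0,0)\}$ by finitely many such neighborhoods. Then for $(h,\e)$ close to $(h^0,0)$ and every $\zeta\in V$ we get a chain $\kappa(\zeta)$ from $\zeta$ to a point $\delta_{1/2}\rho(\zeta)$ with $\rho(\zeta)\in V$. It consists of at most ${\rm const}/\e$ moves, all starting in a fixed compact subset of $U$.

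Concatenate the curves
$$\delta_{2^{-i}}\,\kappa\bigl(\rho^i(\zeta)\bigr),\qquad i=0,1,2,\ldots$$
They converge to the origin, and the planar length of the $i$-th one is at most ${\rm const}\cdot2^{-i}/\e$. This gives the bounds.

For fixed $(h,\e)$ the chains $\kappa(\zeta)$ consist of a bounded number of arcs taken from compact smooth families. So they have admissible parametrizations on $[0,1]$ in which each derivative is bounded uniformly in $\zeta$. Traverse the $i$-th curve in time $(i+1)^{-2}$. The total time is finite, and on the $i$-th interval the derivative of order $p$ is $O(2^{-i}(i+1)^{2p})$. Hence the concatenation is of class $C^\infty$ and all its derivatives vanish at the final moment. $\Box$

\section{Abnormal set of a polynomial (2,4)-distribution}

Take $f=y$, ${\cal L}=\{y=0\}$, $l=1$, $w_1=3$, $s=7$, and
$$h=\eta+a,\qquad a=x^4+y^4+\xi y,\qquad k=3\eta+7(x^4+y^4)+4\xi y .$$
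Let $D_\e$ be the distribution on $\R^4$, with coordinates $(x,y,\xi,z)$, given by
\begin{equation}\label{D4}
d\xi=\e\,y\,(x\,dy-y\,dx),\qquad dz=(x^4+y^4+\xi y)\,y\,(x\,dy-y\,dx).
\end{equation}

\begin{theor}\label{four}
The $(2,4)$-distribution $D_\e$ is bracket generating for every $\e>0$. For all sufficiently small $\e>0$ the abnormal set of the point $p_0=(1,0,1,0)$ contains a neighborhood of $p_0$.
\end{theor}

{\bf Proof.} Put $T=\e\partial_\xi+a\partial_z$. The fields $X_1=\partial_x-y^2T$ and $X_2=\partial_y+xyT$ span $D_\e$, and $xX_1+yX_2=E$. We have
$$[X_1,X_2]=yY,\quad Y=3T+(Ea)\partial_z,\qquad [E,Y]=\bigl(28(x^4+y^4)+4\xi y\bigr)\partial_z .$$
So $D_\e$ is bracket generating where $y\,(7(x^4+y^4)+\xi y)\ne0$. Every point is joined to this set by the horizontal lift of two radial segments. By Nagano's theorem $D_\e$ is bracket generating everywhere.

Let $U=\{\eta<0\}$. For $\zeta\in U$ the function $k$ is convex and proper in $q$, and negative at $q=0$. So $C_\zeta$ is a smooth oval around the origin, transversal to all rays. The line ${\cal L}$ cuts its interior into an upper part $\Omega_+$ and a lower part $\Omega_-$. Since $\vec h=\partial_\xi-y\partial_\eta$, Green's formula shows that the two halves of the oval give
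$$Z_\pm=\Bigl(3\iint_{\Omega_\pm}y\,dx\,dy\Bigr)\partial_\xi-\Bigl(4\iint_{\Omega_\pm}y^2\,dx\,dy\Bigr)\partial_\eta .$$
The first components of $Z_+$ and $Z_-$ have opposite signs, while the second components are both negative. So these fields are linearly independent. Apply Proposition \ref{zeno} to a ball $V$ centered at $(1,-7/3)$, and fix a small $\e$.

Let $(q,\xi,z)$ be close to $p_0$. Define $\eta$ by $k(q,\xi,\eta)=0$ and put $\eta_0=\xi\eta+7\e z/3$. Both numbers are close to $-7/3$. At the point $(x,y,\xi,\eta)=(1,0,1,-7/3)$ the equation $d_\e k=0$ reads $28\,dx+4\,dy=0$, so the line field on $k=0$ is transversal to $y=0$ there. Hence $(q,\xi,\eta)$ is joined by a short admissible curve to a point of ${\cal L}\times V$, and therefore to the origin. The point $(1,0,1,\eta_0)$ itself lies in ${\cal L}\times V$. Thus there is an admissible curve from $(1,0,1,\eta_0)$ to $(q,\xi,\eta)$ passing through the origin.

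Its projection to the $q$-plane lifts to a horizontal curve $\gamma$ of $D_\e$ starting at $p_0$. By (\ref{sys}) and (\ref{D4}), along this curve
$$7\,dz+3\e^{-1}d(\xi\eta)=k\om=0 .$$
By the choice of $\eta_0$, the curve $\gamma$ ends at $(q,\xi,z)$.

Every horizontal curve from $p_0$ determines a trajectory with $\eta(0)=\eta_0$, and its final $z$-coordinate is the integral of $\Lambda$ over this trajectory. By (\ref{var}) the nonzero covector $dz-h\om+\e^{-1}\eta\,d\xi$ annihilates the image of the differential of the endpoint map at $\gamma$. $\Box$

\section{Algebraic structure of conservation laws}

{\bf 4.1 A family of parabolas.} From now on
$$P=\prod_{j=0}^{8}(y-jx),\qquad {\cal L}=\{P=0\},\qquad f=Pf_1,$$
where $f_1$ is an arbitrary nonzero real quadratic form. Thus $m=11$. Take $l=2$, $w_1=13$, $w_2=15$, $s>28$, and
\begin{equation}\label{hk}
h=\eta_1+\eta_2x^2+c_1x+c_2y,\qquad k=13\eta_1+15\eta_2x^2+14(c_1x+c_2y).
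\end{equation}
Here $c=(c_1,c_2)$ is a pair of real homogeneous polynomials in $\xi$ of weight $s-14$ whose Jacobian $\Delta=\det(\partial c/\partial\xi)$ is not identically zero. The system (\ref{sys}) becomes
\begin{equation}\label{sys2}
d\xi_1=\e\om,\qquad d\xi_2=\e x^2\om,\qquad d\eta_i=-\e\Bigl(\frac{\partial c_1}{\partial\xi_i}x+\frac{\partial c_2}{\partial\xi_i}y\Bigr)\om .
\end{equation}

Let $U$ be a connected component of $\{\eta_1\eta_2<0,\ c_2\Delta\neq0\}$. It is invariant under dilations. For $\zeta\in U$ the curve $C_\zeta$ is a parabola $y=\varphi(x)$ which meets each of the nine lines transversally at two real points. These 18 points are distinct. Let $a_1,\ldots,a_{17}$ be the arcs between consecutive ones.

We also need the complex curves $C_\zeta$ for $\zeta\in\C^4$. Call $\zeta$ {\it good} if either $c_2\ne0$ and $\eta\neq0$, or $c_2=0$ and $k$ is a quadratic polynomial in $x$ with distinct nonzero roots. The remaining points form the algebraic set
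$$\{\eta=0\}\cup\{c_2=0,\ \eta_1\eta_2(196c_1^2-780\eta_1\eta_2)=0\}$$
of codimension 2. For good $\zeta$ we have $d_qk\neq0$ on $C_\zeta$, and $C_\zeta$ is a parabola, a line missing the origin, or a pair of parallel lines missing the origin.

A point of $C_\zeta$ is {\it marked} if $C_\zeta$ meets at least one of the nine complex lines $y=jx$ transversally at it. A {\it period} of a planar form at $\zeta$ is its integral over a path in $C_\zeta$ with marked ends. By the implicit function theorem such a path deforms to the nearby curves with its ends remaining marked, and the period is holomorphic in $\zeta$.

Let $B$ be the complex vector space with basis $(e_1,e_2,e_3,e_4)=(1,x^2,x,y)$.

\begin{lemma}\label{periods}
Let $\zeta$ be good. Then each component of $C_\zeta$ has marked points. If $b\in B$ and all periods of $b\,\om$ at $\zeta$ vanish, then $b$ is a constant multiple of $k(\cdot,\zeta)$.
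\end{lemma}

{\bf Proof.} Parametrize a component by $x$ if it is a parabola, and affinely if it is a line. On it $b\,\om=d\Phi$ for a polynomial $\Phi$, which can be chosen to vanish at all marked points. These zeros are at least double, since $f$ vanishes there. There are three cases.

On a line, $\deg\Phi\le 11+2+1=14$, and there are at least 8 marked points.

On a parabola, $\deg\Phi\leq22+2+2+1=27$. If the parabola misses the origin, at most two of the nine lines are tangent to it, so there are at least 14 marked points.

If the parabola passes through the origin, then the origin is marked and is a zero of $\Phi$ of order at least 12. There are at least 8 other marked points.

In each case $\Phi$ has more zeros than its degree allows, so $\Phi=0$. The component is not a line through the origin, so neither $f$ nor $\varpi$ vanishes identically on it. Hence $b$ vanishes on $C_\zeta$ and is divisible by $k$. If $\deg k=2$, we are done. If $\deg k=1$, then $k$ involves $y$, while the quadratic part of $b$ is a multiple of $x^2$. So the quotient $b/k$ is again constant. $\Box$
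\medskip

Write $h=\sum h_\alpha e_\alpha$ and $k=\sum k_\alpha e_\alpha$, and define polynomial vector fields on $W$ by
$$Y_{\alpha\beta}=k_\beta\vec h_\alpha-k_\alpha\vec h_\beta .$$

\begin{lemma}\label{brgen}
The fields $Y_{\alpha\beta}$ and their pairwise brackets span the tangent space at every point of $\C^4$ where $\Delta\ne0$. The fields $Z_1,\ldots,Z_{17}$ are bracket generating on $U$.
\end{lemma}

{\bf Proof.} Where $\Delta\neq0$ the four fields $\vec h_\alpha$ form a frame. Let
$$\vartheta=13\eta_1\,d\xi_1+15\eta_2\,d\xi_2-\frac{14}{s-14}\bigl(13\xi_1\,d\eta_1+15\xi_2\,d\eta_2\bigr).$$
This form vanishes only at $\zeta=0$, where $\Delta=0$. Euler's identity for $c_1,c_2$ gives $\vartheta(\vec h_\alpha)=k_\alpha$. So the $Y_{\alpha\beta}$ span $\ker\vartheta$ where $\Delta\ne0$. The form $d\vartheta$ is symplectic, hence it does not vanish on the three-dimensional space $\ker\vartheta$. This proves the first statement.

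By Lemma \ref{periods}, for $\zeta\in U$ the functionals $\mu_j(b)=\int_{a_j}b\,\om$ span the annihilator of $k$ in $B^*$. Since $Z_j=\sum_\alpha\mu_j(e_\alpha)\vec h_\alpha$, the fields $Z_j$ also span $\ker\vartheta$. $\Box$
\medskip

{\bf 4.2 Conservation laws of the averaged system.} Fix a closed ball $V\subset U$ with center $\zeta^*$.

\begin{prop}\label{avlaws}
Let $\theta$ be a planar form with $J^\theta(\sigma)=0$ for every closed averaged path $\sigma$ based at $\zeta^*$. Then
\begin{equation}\label{decomp}
\theta=d_qF+\vec h(S)\,\om+k\psi,
\end{equation}
where $F(q,\zeta)$ and $S(\zeta)$ are polynomials, and $\psi$ is a planar form whose pullback to each line of ${\cal L}$ vanishes for all $\zeta$.
\end{prop}

{\bf Proof.} By the homotopy formula for $E$, the form $\theta$ is the sum of a form $d_qF$ and a polynomial multiple of $\varpi$. The first summand does not contribute to $J_j^\theta$. So we may assume that $\theta$ is a multiple of $\varpi$, and then $J_j^\theta=\int_{a_j}\theta$.
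\smallskip

{\it Step 1: construction of $S$.} Consider the orbit of $(\zeta^*,0)$ under the fields $Z_j+J_j^\theta\partial_u$ on $U\times\R$. Its projection to $U$ is a surjective submersion by Lemma \ref{brgen}, and it is injective by the hypothesis. So the orbit is the graph of a smooth function $S$ with $Z_jS=J^\theta_j$. By the definition of $Z_j$, this says that all periods of $\theta-\vec h(S)\om$ vanish for $\zeta\in U$.
\smallskip

{\it Step 2: $S$ is a polynomial.} Call $\zeta\in\C^4$ {\it generic} if $C_\zeta$ is a parabola $y=\varphi(x)$ and $P(x,\varphi(x))$ has 18 simple roots. Such points form a Zariski open set containing $U$. For generic $\zeta$ and $b\in B$, the periods of $\theta-b\,\om$ vanish if and only if the primitive of this form along the parabola is congruent to a constant modulo $P(x,\varphi(x))$. This is a linear system for $b$ with coefficients rational in $\zeta$. It is solvable on the Zariski dense set $U$, so it has a rational solution $b(\zeta)$. By Lemma \ref{periods} the solution is unique modulo $k$. Hence the rational function $b\wedge k$, with values in $\bigwedge^2B$, agrees on $U$ with $\vec h(S)\wedge k$. The components of the latter are the functions $Y_{\alpha\beta}S$.

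Let $\zeta_0$ be good, and let $B'$ be a complement to $k(\cdot,\zeta_0)$ in $B$. By Lemma \ref{periods} there are three paths in $C_{\zeta_0}$ with marked ends such that the integrals of $b'\om$ over them determine $b'\in B'$. Deform these paths to nearby $\zeta$. For generic $\zeta$ the representative in $B'$ of $b(\zeta)$ modulo $k$ solves a $3\times3$ linear system whose coefficients are holomorphic and whose matrix is invertible near $\zeta_0$. So $b\wedge k$ is holomorphic near $\zeta_0$. A rational function without poles outside a set of codimension 2 is a polynomial. Thus all $Y_{\alpha\beta}S$ are polynomials.

Then the derivatives of $S$ along the brackets of the $Y_{\alpha\beta}$ are polynomials too. By Lemma \ref{brgen}, $dS$ is a rational form with poles only on $\Delta=0$. Suppose that it has a pole of order $p\geq1$ along an irreducible factor $\pi(\xi)$ of $\Delta$. For
$$Y=Y_{12}=15\eta_2\partial_{\xi_1}-13\eta_1\partial_{\xi_2}$$
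the polynomial $Y\pi$ is not divisible by $\pi$, because $\pi$ cannot divide both of its partial derivatives. So the Lie derivative $L_Y\,dS$ has a pole of order $p+1$. This is impossible, since $L_Y\,dS=d(YS)$ is polynomial. Hence $S$ is a polynomial.
\smallskip

{\it Step 3: forms without periods.} This step follows the classical argument for Abelian integrals \cite{il,gav}. Replace $\theta$ by $\theta-\vec h(S)\om$, which is still a multiple of $\varpi$. Now its periods vanish on $U$, and hence for all generic $\zeta$.

The hypersurface $\Sigma=\{k=0\}\subset\C^6$ is an affine space with coordinates $(x,y,\xi_1,\xi_2,\eta_2)$. For $(q,\zeta)\in\Sigma$ with $\zeta$ generic, let $\Phi(q,\zeta)$ be the integral of $\theta$ along $C_\zeta$ from any marked point to $q$. This is a rational function on $\Sigma$, since it is a primitive along the parabola minus the constant remainder of that primitive modulo $P(x,\varphi(x))$. It extends holomorphically to every point of $\Sigma$ over a good $\zeta$: join this point to a marked point of the same component and deform the path.

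The other points of $\Sigma$ form a set of dimension at most 3. Indeed, they lie over a two-dimensional set of values of $\zeta$. The fibers have dimension at most 1, except for two-dimensional fibers over the set $\{\eta=0,\ c=0\}$, which has dimension at most 1. As $\dim\Sigma=5$, the function $\Phi$ is a polynomial in $(x,y,\xi_1,\xi_2,\eta_2)$. By construction it vanishes on each hyperplane $y=jx$.

On $\Sigma$ the form $\theta-d_q\Phi$ annihilates the vector $(k_y,-k_x)$. The polynomials $k_x=14c_1+30\eta_2x$ and $k_y=14c_2$ are coprime. Therefore
$$\theta-d_q\Phi=G\,d_qk+k\chi$$
for a planar form $\chi$ and a polynomial $G$ independent of $\eta_1$. Pull this identity back to a line $y=jx$. The left side vanishes. The pullback of $d_qk$ is nonzero and independent of $\eta_1$, whereas $k$ involves $\eta_1$. So $G$ vanishes on the line, and then so does the pullback of $\chi$. Finally,
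$$\theta=d_q(\Phi+Gk)+k(\chi-d_qG),$$
and taking real parts we get (\ref{decomp}). $\Box$

\begin{remark}\label{weights}
{\rm The maps $F\mapsto d_qF$ and $S\mapsto\vec h(S)\om$ preserve weights, and $k$ has weight $s-13$. So if $\theta$ has weight at most $s$, we can take $F$ and $S$ of weight at most $s$ and $\psi$ of weight at most 13. The coefficients of such $\psi$ do not depend on $\zeta$.} $\Box$
\end{remark}

{\bf 4.3 Conservation laws of admissible curves.} Fix $r\geq2$, put $(x_1,x_2)=(x,y)$, and introduce further coordinates $x_3,\ldots,x_r$ of weight 1. An {\it admissible loop} is a $C^\infty$ curve in $\R^r\times W$ starting at $0$, with all derivatives vanishing at its ends, whose part $(q,\zeta)$ is an admissible curve ending at the origin. The coordinates $x_3,\ldots,x_r$ are otherwise arbitrary and need not return to zero.

Let ${\cal N}$ be the space of polynomial forms $\psi=\sum_{i=1}^r\psi_i(q)\,dx_i$ of weight at most 13 whose pullbacks to the nine hyperplanes $y=jx$ vanish. This space does not depend on $s$, $c$ or $\e$. For $\psi\in{\cal N}$ the form $k\psi$ vanishes along admissible loops, because at almost every moment with $k\neq0$ such a loop lies in one of these hyperplanes and is tangent to it.

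\begin{prop}\label{laws}
Fix $f$ and a pair $c^0$ with nonzero Jacobian. For all $(c,\e)$ sufficiently close to $(c^0,0)$ with $\e>0$ the following holds. If a polynomial form $\theta=\sum_{i=1}^r\theta_i(q,\zeta)\,dx_i$ of weight at most $s$ has zero integral over every admissible loop, then
$$\theta=d_\e F+k\psi$$
for some polynomial $F(q,\zeta)$ and some $\psi\in{\cal N}$.
\end{prop}

{\bf Proof.} Take $U$, $V$ and $\zeta^*$ corresponding to $c^0$. By Lemma \ref{brgen}, Proposition \ref{zeno} applies.

First consider the finite-dimensional space $\Theta$ of planar forms of weight at most $s$. For $F$, $S$, $\psi$ as in Proposition \ref{avlaws} and Remark \ref{weights} put
$$T_{c,\e}(F,S,\psi)=d_qF+\e\,\vec h(F)\,\om+\vec h(S)\,\om+k\psi\in\Theta .$$
This linear map depends continuously on $(c,\e)$, including $\e=0$. For $\e>0$ its value equals $d_\e(F+S/\e)+k\psi$. So the forms in its image have the required shape and have zero integrals over admissible loops.

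Let $\Theta'$ be a complement to the image of $T_{c^0,0}$. For nearby parameters we still have $\Theta=\Theta'+{\rm Im}\,T_{c,\e}$. It is therefore enough to show that for such parameters no nonzero form in $\Theta'$ has zero integrals over all admissible loops.

Otherwise there are $(c_\nu,\e_\nu)\to(c^0,0)$ and such forms $\theta_\nu\in\Theta'$ of norm 1. We may assume that they converge to some $\theta\in\Theta'\setminus\{0\}$. Let $\sigma$ be a closed averaged path based at $\zeta^*$, and let $L$ be a positive integer. For large $\nu$ form an admissible loop from three parts:
\begin{itemize}
\item the reverse of a curve from $(0,\zeta^*)$ to the origin, given by Proposition \ref{zeno};
\item the chain of moves approximating $\sigma$ traversed $L$ times, which ends in $V$;
\item a curve back to the origin, again given by Proposition \ref{zeno}.
\end{itemize}
The integrals of $\e_\nu\theta_\nu$ over the first and the last part are bounded by a constant independent of $\nu$ and $L$. By Lemma \ref{euler} the integral over the middle part tends to $LJ^\theta(\sigma)$. The sum of the three integrals is zero and $L$ is arbitrary, so $J^\theta(\sigma)=0$. By Proposition \ref{avlaws} and Remark \ref{weights}, $\theta\in{\rm Im}\,T_{c^0,0}$. This contradiction settles the planar case.

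Now let $\theta$ be as in the statement. Using loops with $x_3=\ldots=x_r=0$, we see that the planar case applies to $\theta_1dx+\theta_2dy$. Let $i\geq3$, and let $(q,\zeta)$ be a point joined to the origin by an admissible curve. Go to this point, increase $x_i$ by 1, and return along the same curve. The integral of $\theta$ over this admissible loop is $\theta_i(q,\zeta)$. So $\theta_i$ vanishes on ${\cal L}\times V$, and also on the open part of the hypersurface $k=0$ swept out by moves starting in $V$. Hence $\theta_i$ is divisible by $Pk$, that is, $\theta_i\,dx_i\in k{\cal N}$. $\Box$

\section{Abnormal set of free nilpotent distributions}

{\bf 5.1 Preliminaries.} Let $G=G_{r,s}$, let $e$ be its identity, and let $X_1,\ldots,X_r$ be the left-invariant generators. Polynomials on $G$ are taken in exponential coordinates and are graded by the dilations of $G$. The coordinates $x_1,\ldots,x_r$ of weight 1 identify horizontal curves starting at $e$ with curves in $\R^r$ starting at $0$.

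The homogeneous polynomials of weight $w$ form the dual space of the degree $w$ part of the enveloping algebra. For $w\leq s$ the words $X_{i_1}\cdots X_{i_w}$ are a basis of this part. It follows that for any polynomials $F_1,\ldots,F_r$ of weight at most $s-1$ there is a unique polynomial $F$ with $F(e)=0$ and $X_iF=F_i$. We write
$$F=\int\sum_i F_i\,dx_i ,$$
since $F(g)$ is the integral of this form over any horizontal curve from $e$ to $g$. This is where the freeness of $G$ is used.

Fix $f$, $c$ and $\e$. Integrating (\ref{sys2}) successively from zero initial values, we regard $\xi_1,\xi_2,\eta_1,\eta_2$, and hence $k$, as homogeneous polynomials on $G$. In the same way
\begin{equation}\label{zdef}
z=\int\Lambda=\int(c_1x+c_2y)\,\om
\end{equation}
is a polynomial on $G$ of weight $s$.

Fix a homogeneous basis of ${\cal N}$. For its element $\psi$ of weight $w$ define
\begin{equation}\label{Idef}
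I_\psi=\int k\psi,\qquad I_{\psi,i_1\ldots i_p}=\int I_{\psi,i_1\ldots i_{p-1}}\,dx_{i_p},\qquad w+p\leq13 .
\end{equation}
These are homogeneous polynomials on $G$ of weights $s-13+w+p\leq s$. They vanish identically along the lifts of admissible loops. Denote their linear span by ${\cal I}$.
\medskip

{\bf 5.2 The group of admissible loops.} Let $\Gamma\subset G$ be the set of endpoints of the horizontal lifts of admissible loops.

\begin{prop}\label{group}
If the conclusion of Proposition \ref{laws} holds for $(c,\e)$, then $\Gamma$ is the common zero set of $x,y,\xi_1,\xi_2,\eta_1,\eta_2$ and the functions {\rm(\ref{Idef})}.
\end{prop}

{\bf Proof.} All the listed functions vanish on $\Gamma$. We prove the converse.

Admissible loops can be concatenated, reversed and dilated, so $\Gamma$ is a subgroup invariant under dilations. The dilations join each of its elements to $e$. By Yamabe's theorem \cite{yam} an arcwise connected subgroup of a Lie group is a connected Lie subgroup. Thus $\Gamma=\exp\mathfrak a$ for a graded subalgebra $\mathfrak a$.

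Choose a graded complement $\mathfrak b$ to $\mathfrak a$. The map $(u,v)\mapsto\exp u\,\exp v$ from $\mathfrak a\times\mathfrak b$ to $G$ commutes with dilations. By the Campbell--Hausdorff formula it is triangular, so it has a polynomial inverse. The coordinates of $v$ are then homogeneous polynomials on $G$ of positive weights at most $s$. They are invariant under left translations by $\Gamma$, and their common zero set is $\Gamma$. So it suffices to prove the following claim:

\smallskip
{\it every homogeneous polynomial $F$ of weight $w\leq s$ which is invariant under left translations by $\Gamma$ belongs to $\R[q,\zeta]+{\cal I}$.}
\smallskip

We use induction on $w$, the case $w=0$ being trivial. The polynomials $X_iF$ are also invariant. So $X_iF=\theta_i(q,\zeta)+I_i$, where $\theta_i$ and $I_i\in{\cal I}$ can be taken homogeneous of weight $w-1$. By (\ref{Idef}), $I=\int\sum I_i\,dx_i$ belongs to ${\cal I}$. Both $F$ and $I$ vanish on $\Gamma$, so the form $\theta=\sum\theta_i\,dx_i$ has zero integral over every admissible loop. By Proposition \ref{laws}, $\theta=d_\e\widetilde F+k\psi$ with $\psi\in{\cal N}$. Hence
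$$F=\widetilde F(q,\zeta)-\widetilde F(0,0)+\int k\psi+I,$$
which proves the claim. $\Box$

\begin{lemma}\label{count}
The number of functions in {\rm(\ref{Idef})} is at most $8r^{12}$.
\end{lemma}

{\bf Proof.} A form $\sum\psi_i(q)\,dx_i$ of weight $w\le 13$ belongs to ${\cal N}$ if and only if $P$ divides $x\psi_1+y\psi_2$ and $\psi_3,\ldots,\psi_r$. So the weight $w$ part of ${\cal N}$ has dimension
$$(w-1)+\max(w-8,0)+(r-2)\max(w-9,0)\leq r(w-1).$$
There are at most $2r^{13-w}$ words $i_1\ldots i_p$ with $0\le p\leq13-w$. The total is at most
$$2r^{14}\sum_{w\geq1}(w-1)r^{-w}=\frac{2r^{14}}{(r-1)^2}\leq8r^{12}.\qquad\Box$$

{\bf 5.3 Choice of the parameters.} It remains to adjust $f$, $\e$ and $c$ to a given point of $G$.

\begin{theor}\label{main}
Let $r\geq2$ and $s\geq2000\,r^{12}$. Then every point of $G_{r,s}$ is the endpoint of an abnormal trajectory of class $C^\infty$ starting at the identity. In particular, the endpoint map of $G_{r,s}$ has no regular values.
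\end{theor}

{\bf Proof.} Let $g\in G$. Linear changes of the generators induce automorphisms of $G$ preserving the distribution, so we may assume that $y(g)=0$. Write $g=g'\exp(x(g)X_1)$. Then $q(g')=0$.
\smallskip

{\it Choice of $f$.} By (\ref{sys2}) the conditions $\xi_1(g')=\xi_2(g')=0$ are two homogeneous linear equations on $f_1$, independent of $c$ and $\e$. The space of quadratic forms has dimension 3. Fix a nonzero solution $f_1$.
\smallskip

{\it Choice of $\e$.} Let ${\cal R}$ be the space of homogeneous polynomials in $\xi_1,\xi_2$ of weight $s-209$. Since the weights 13 and 15 are coprime,
\begin{equation}\label{dimR}
\dim{\cal R}\geq\Bigl\lfloor\frac{s-209}{195}\Bigr\rfloor>8r^{12}+2 .
\end{equation}
To $R\in{\cal R}$ assign the pair $c=(\xi_1^{15}R,\ \xi_2^{13}R)$ of weight $s-14$. For $R\neq0$ its Jacobian is nonzero. Indeed, contracting $dc_1\wedge dc_2=0$ with the generator of dilations would show that $c_1/c_2$ is constant. The unit sphere of ${\cal R}$, in any norm, is compact. So we can fix $\e>0$ such that the conclusions of Propositions \ref{zeno} and \ref{laws} hold for all $R$ in this sphere, with $V$ taken from a finite list of balls.
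\smallskip

{\it Choice of $c$.} With $f$ and $\e$ fixed, the functions $\xi_1,\xi_2$ on $G$ do not depend on $R$. The functions $\eta_1,\eta_2,k$, and therefore all functions (\ref{Idef}), depend on $R$ linearly. By Lemma \ref{count} and (\ref{dimR}) there is a unit vector $R$ for which $\eta_1$, $\eta_2$ and all functions (\ref{Idef}) vanish at $g'$. By Proposition \ref{group}, $g'\in\Gamma$.

Take an admissible loop whose lift ends at $g'$, and continue it along the $x$-axis, which belongs to ${\cal L}$. We get a $C^\infty$ horizontal curve $\gamma$ from $e$ to $g$ along which $fk=0$. Moreover, $\zeta(g)=0$.
\smallskip

{\it The curve $\gamma$ is abnormal.} The form $\Lambda$ vanishes where $\zeta=0$. So by (\ref{var}) and (\ref{zdef}), for any horizontal curve from $e$ to $g$ and any horizontal variation $v$ of it with $v(0)=0$,
\begin{equation}\label{last}
dz_g\bigl(v(1)\bigr)=\int_0^1fk\;(dx\wedge dy)(v,\dot q)\,dt .
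\end{equation}
Thus $dz_g$ annihilates the image of the differential of the endpoint map at $\gamma$.

We must check that $dz_g\neq0$. Otherwise (\ref{last}) implies that $fk\,\dot q=0$ almost everywhere along {\it every} horizontal curve from $e$ to $g$. By Proposition \ref{zeno} there is a horizontal curve from $e$ to a point with $q=0$ and $\zeta\in V$. At this point $k=13\eta_1\neq0$. Continue the curve by a short radial segment which does not lie in $\{f=0\}$, and then join its end to $g$ by the Rashevskii--Chow theorem. On the interior of the radial segment $fk\,\dot q\neq0$, a contradiction. $\Box$

\begin{remark}
{\rm We have not tried to optimize the bound on $s$, and we do not know the least step for which the Sard property fails in $G_{2,s}$. By \cite{bv} it is greater than 4. Theorems \ref{four} and \ref{main} say nothing about the minimizing Sard conjecture, which concerns only length minimizing abnormal trajectories. The endpoints of those form a set with empty interior \cite{smooth}.} $\Box$
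\end{remark}

\end{document}
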